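\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Prob}{\mathsf P}
\newcommand{\E}{\mathsf E}
\newcommand{\G}{\mathsf G}
\newcommand{\bq}{\mathbf q}
\newcommand{\bv}{\mathbf v}
\newcommand{\be}{\mathbf e}
\newcommand{\bz}{\mathbf z}

\begin{document}

\title{Boltzmann's equation up to the recurrence time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We consider $N$ hard disks of diameter $\epsilon$ in a planar dispersing billiard table. The motion is deterministic and the initial state is far from equilibrium. If $N\to\infty$ and $N$ is at most a small power of $1/\epsilon$, we show that the distribution of speeds follows the nonlinear homogeneous Boltzmann equation for a number of mean free times that is exponentially large in $N$. This order is optimal: to leading order in the exponent, the gas returns to its initial macroscopic state after a time $e^{N\Delta S}$, where $\Delta S$ is the entropy per particle gained during relaxation.
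\end{abstract}

\section{Introduction}

The Boltzmann equation describes the relaxation of a dilute gas. For a homogeneous gas of hard disks it reads, in the usual notation,
\begin{equation}\label{boltz}
\partial_t f=\int_{\R^2}\int_{S^1}B\,(f'f'_*-ff_*)\,d\omega\,dv_*,
\qquad B=\big((v-v_*)\cdot\omega\big)_+ .
\end{equation}
Its solutions approach a Maxwellian and never come back. Zermelo \cite{Zer} objected that a bounded Hamiltonian system does come back, and Boltzmann \cite{Bol} replied that the return takes an immensely long time. In the picture accepted since then, $N$ particles obey the equation for a time exponential in $N$, and return after a time $e^{N\Delta S}$. To our knowledge, this has not been proved for any isolated Hamiltonian system of interacting particles.

The existing derivations of the equation cover much shorter times. Lanford's theorem \cite{Lan} holds for a fraction of a mean free time. Deng, Hani and Ma \cite{DHM1} extended it to any fixed interval on which the solution is regular (see also \cite{Bou}). On the torus, they reached a number of mean free times growing like a power of $\log|\log\epsilon|$ \cite{DHM2}. Times of a similar order appear in the linear results of \cite{BGS,Fou}. The global result of \cite{IP} concerns a cloud that disperses without relaxing.

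Exponentially long times are understood for stochastic models \cite{Kac1}, and for gases without interaction \cite{Bec,DP}. In the presence of interaction, Liouville's theorem is of no direct help. It shows that an equilibrium gas looks atypical with an exponentially small probability, but the initial states of interest have themselves an exponentially small probability. Mixing does not help either, since no rate is available for three or more hard disks.

A more tractable regime is that of rare collisions, in which a particle equilibrates with its container between two interactions. It was put forward for billiards by Gaspard and Gilbert \cite{GG}; see \cite{BGN,BGST} for the difficulties of the deterministic problem, and \cite{DN} for the law of the first collision of two small disks. Huveneers \cite{Huv} treated this regime for a chain of particles whose velocities are flipped at random. He expands the evolution around the uncoupled one by Duhamel's formula. The first-order term is computed from the mixing of the uncoupled dynamics in total variation. The second-order term, made of recollisions, is small under a diophantine condition on the speeds. The estimate can then be iterated, because Markov operators contract total variation.

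Here we use this idea to establish Boltzmann's picture for hard disks in a dispersing table. The idea needs a noise, and the new point is that a noise can be added to the deterministic dynamics without changing its statistics. Over a time $R$, random kicks of size $R^{-K}$ have no visible effect on the law of the trajectory. The obstacles amplify such kicks in a time of order $\log R$. If collisions are rare, this is short compared with the time between two of them, even when $R$ is exponentially large in $N$. Huveneers' expansion then shows that the kicked gas relaxes, and the Markov property does the rest.

Section \ref{sec:model} presents the model and the results, and Section \ref{sec:dyn} the auxiliary dynamics. The theorems are deduced in Section \ref{sec:proof} from two lemmas. The first one, on rare collisions, is proved in Section \ref{sec:kac}; the second one, which removes the noise, in Section \ref{sec:noise}. Section \ref{sec:unc} contains two estimates on the uncoupled dynamics.

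\section{Model and results}\label{sec:model}

\subsection{The model}

Let $Q$ be the two-dimensional torus from which finitely many convex obstacles have been removed. The obstacles have disjoint closures and $C^3$ boundaries of positive curvature. The horizon is finite: every straight line enters the interior of an obstacle.

We consider $N$ disks of unit mass and diameter $\epsilon$, with centers $q_i\in Q$, velocities $v_i$ and energies $e_i=|v_i|^2/2$. A configuration is admissible if $|q_i-q_j|\ge\epsilon$ for $i\neq j$. The centers move freely and rebound specularly on $\partial Q$. When $q_j=q_i+\epsilon\omega$ and $(v_i-v_j)\cdot\omega>0$, the two disks collide:
\begin{equation}\label{coll}
v_i'=v_i-\big((v_i-v_j)\cdot\omega\big)\omega,\qquad
v_j'=v_j+\big((v_i-v_j)\cdot\omega\big)\omega .
\end{equation}
This flow is defined almost everywhere and preserves Lebesgue measure.

Let $w(q,v)$ be a bounded probability density on $Q\times\R^2$, compactly supported and Lipschitz in $v$ uniformly in $q$. We choose units in which its mean energy is $1$. Initially the disks are independent with density $w$, conditioned on being admissible. There is no other randomness.

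A disk collides at a rate of order $N\epsilon/|Q|$. We write $s$ for the microscopic time and $t=sN\epsilon/|Q|$ for the kinetic time. Positions and directions are randomized by the obstacles between collisions, so the macroscopic state is the distribution of speeds. We record it as the radial measure
\[
\pi_t=\frac1N\sum_{i=1}^N\sigma_{|v_i|},
\]
where $\sigma_r$ is the uniform probability on the circle of radius $r$, and the velocities are taken at kinetic time $t$.

\subsection{The results}

The statements use the following objects.
\begin{enumerate}
\item The density $f_0$ is the average of $\int w(q,\cdot)\,dq$ over rotations, and $f_t$ is the energy conserving solution of \eqref{boltz} started from $f_0$.
\item The Maxwellian is $M(v)=(2\pi)^{-1}e^{-|v|^2/2}$, and $H(g)=\int g\log(g/M)$. Since $f_0$ and $M$ have the same energy, $\Delta S:=H(f_0)>0$ is the difference of their entropies.
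\item The distance $d$ is the bounded Lipschitz distance between probability measures.
\item For $\alpha>0$, the recurrence time is $\tau_\alpha=\inf\{t\ge1: d(\pi_t,f_0)\le\alpha\}$.
\end{enumerate}
There is an absolute constant $a>0$ such that both theorems below hold in the limit
\begin{equation}\label{limit}
N\to\infty,\qquad N\le\epsilon^{-a}.
\end{equation}

\begin{theorem}\label{thm1}
For every $\alpha>0$ there is $c>0$ such that
\[
\Prob\Big(\sup_{0\le t\le e^{cN}}d(\pi_t,f_t)>\alpha\Big)\to0 .
\]
\end{theorem}

\begin{theorem}\label{thm2}
For every $\kappa>0$ there is $\alpha_0>0$ such that, for $0<\alpha<\alpha_0$,
\[
\Prob\Big(e^{N(\Delta S-\kappa)}\le\tau_\alpha\le e^{N(\Delta S+\kappa)}\Big)\to1 .
\]
\end{theorem}

\subsection{Remarks}

\begin{remark}
By Theorem \ref{thm2}, the conclusion of Theorem \ref{thm1} fails if $c>\Delta S$ and $\alpha$ is small. The duration of validity of the equation is therefore exponential in $N$, and not longer.
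\end{remark}

\begin{remark}
The scaling \eqref{limit} is more dilute than the Boltzmann--Grad scaling $N\epsilon\sim1$, and the obstacles are essential to the proof. Our theorems do not contain those of \cite{DHM1,DHM2}, and say nothing about spatially inhomogeneous solutions. We have made no effort to optimize $a$.
\end{remark}

\begin{remark}
Lemmas \ref{lem:kac} and \ref{lem:noise} also show that, up to kinetic time $N^5$, the energies of the deterministic gas follow the isotropic form of Kac's master equation \cite{Kac2}. We do not claim this up to exponential times, over which recollisions do occur. Beyond time $N^5$ we only use that the noisy dynamics is Markovian and preserves the Gibbs measure.
\end{remark}

\begin{remark}
No diophantine hypothesis is made. As in \cite{Huv}, some pairs of speeds have to be avoided. Here, however, each collision creates new speeds with a continuous law, and these avoid the exceptional set with high probability.
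\end{remark}

\subsection{Notations}

\textbf{Constants.} Multiplicative constants $C,c$ may depend on $Q$ and $w$, but not on $N$, $\epsilon$ or time. We always assume $\epsilon$ small.

\noindent\textbf{Scales.} With $K\geq1$ the absolute constant of Lemma \ref{lem:shadow}, we set
\[
a=\frac1{100(2K+1)},\quad \Lambda=\epsilon^{-a},\quad
\delta=e^{-\Lambda^3},\quad\theta=\Lambda^{11},\quad m=\lceil\Lambda^8\rceil,\quad\Theta=m\theta .
\]
Thus $N\le\Lambda$ and $\epsilon\le\Lambda^{-300}$. Microscopic time is divided into \emph{steps} of length $\theta$ and \emph{blocks} of length $\Theta$. A block lasts $h=N\epsilon\Theta/|Q|\ll1$ in kinetic time.

\noindent\textbf{Phase space.} We write $z=(\bq,\bv)$ and $\be=(e_1,\dots,e_N)$. The total energy is at most $CN$, so that $|\bv|\le\Lambda$. The total variation norm is denoted by $\|\cdot\|$.

\section{The dynamics}\label{sec:dyn}

\subsection{Noisy and uncoupled dynamics}

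Fix a smooth even probability density $k$ on $\R^3$, supported in the open unit ball. A \emph{kick} draws independent vectors $(\zeta_i,\zeta_i')\in\R^2\times\R$ with density $k$, translates $q_i$ by $\delta\zeta_i$, and rotates $v_i$ by the angle $\delta\zeta_i'$. If the result is not an admissible configuration in $Q^N$, the kick is \emph{rejected} and nothing moves. Kicks do not change the energies.

A step of the \emph{noisy dynamics} consists of a kick, the deterministic motion during a time $\theta$, and another kick. We call $\mathcal P$ its transition operator and $\tilde\pi_t$ its empirical measure. Non-admissible configurations are left fixed.

Under the Gibbs measure $\G$, the positions are uniform among admissible configurations and the velocities are independent with law $M$. The flow preserves $\G$, and a kick is self-adjoint in $L^2(\G)$. Hence $\mathcal P$ preserves $\G$, as well as its product with any function of the total energy. If $\iota$ denotes the reversal of velocities, then
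\begin{equation}\label{rev}
\mathcal P^*=\iota\,\mathcal P\,\iota\quad\text{in }L^2(\G).
\end{equation}

The \emph{uncoupled dynamics} is defined in the same way, except that the disks ignore each other. The kick of a disk is then rejected only if it takes that disk out of $Q$. This dynamics preserves the measure $\Pi_\be$ under which the energies are $\be$, while the positions $q_i$ and the directions $\phi_i$ are independent and uniform.

Two uncoupled disks have a \emph{contact} when $q_j=q_i+\epsilon\omega$ with $|\omega|=1$. The contact is an \emph{encounter} if $(v_i-v_j)\cdot\omega>0$. Under $\Pi_\be$, the contacts of a given pair have the intensity
\begin{equation}\label{flux}
\frac{\epsilon}{|Q|^2}\,\mathbf 1_Q(q_i+\epsilon\omega)\,\big|(v_i-v_j)\cdot\omega\big|\;ds\,dq_i\,d\omega\,\frac{d\phi_i\,d\phi_j}{(2\pi)^2},
\end{equation}
the other disks being independent and uniform.

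\subsection{The Kac process}

This is the jump process of energies with generator
\[
\mathcal L\varphi(\be)=\frac1{2N}\sum_{i\ne j}\int\big((v_i-v_j)\cdot\omega\big)_+\big(\varphi(\be')-\varphi(\be)\big)\,d\omega\,\frac{d\phi_i\,d\phi_j}{(2\pi)^2},
\]
where $\be'$ results from \eqref{coll}. It is reversible for the law of $\be$ under $\G$. We start it from the energies of independent velocities of law $f_0$. Its density with respect to $\G$ is denoted by $F_t$, and its empirical measure by $\hat\pi_t$. Note that $F_t\le C^N$.

Let $N^{-1}j(x)\,dx$ be the rate at which the pair $(1,2)$ jumps to $e_1'\in dx$. For every measurable $A\subset\R$,
\begin{equation}\label{kernel}
\int_Aj\le C|A|^{1/2},\qquad\text{and}\qquad j(x)\ge\frac{c}{\sqrt{e_1+e_2}}\quad\text{for }0<x<e_1+e_2 .
\end{equation}
To see this, fix $\omega$ by rotation invariance. The variables $u_i=v_i\cdot\omega$ are independent, with densities $\pi^{-1}(2e_i-u^2)^{-1/2}$. The rate is $2\pi(u_1-u_2)_+$, and $e_1'=e_1+(u_2^2-u_1^2)/2$. Given $u_i$ for the slower disk, the event $e_1'\in A$ has probability at most $C(|A|/\max e_i)^{1/2}$. This gives the first bound. For $x>e_1$, summing over the signs of $u_1,u_2$ gives
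\[
j(x)=\frac4\pi\int_0^{\sqrt{2\min(e_1,e_2')}}\frac{du}{\sqrt{(2e_1-u^2)(2e_2'-u^2)}}\ge\frac{2}{\sqrt{2(e_1+e_2)}},
\]
where $e_2'=e_1+e_2-x$. The case $x<e_1$ is symmetric.

Sasada \cite{Sas} proved that, for the uniform measure on the simplex $\{\sum e_i=N\mathcal E\}$,
\[
\mathrm{Var}\,\varphi\le C\mathcal E^{-1/2}N^2\sum_{i=1}^{N-1}\E\big[(e_i+e_{i+1})^{1/2}\,\mathrm{Var}_{i,i+1}\,\varphi\big].
\]
Here $\mathrm{Var}_{i,i+1}$ is the variance given the other energies. With \eqref{kernel}, it follows that
\begin{equation}\label{gap}
\mathcal L\text{ has a spectral gap at least }cN^{-3}\text{ on each simplex with }\mathcal E\ge1/2 .
\end{equation}

\subsection{The limit equation}

We use two known facts.
\begin{enumerate}
\item[(B1)] Equation \eqref{boltz} has exactly one measure-valued weak solution which starts from $f_0$ and whose energy never exceeds its initial value. This solution conserves energy \cite{LM}. By uniqueness, it is radial.
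\item[(B2)] One has $H(f_T)=H(f_0)-\int_0^TD(f_t)\,dt$, where
\[
D(f)=\frac12\int B\,ff_*\log\frac{ff_*}{f'f_*'}
\]
is nonnegative and vanishes only at Maxwellians. Moreover $H(f_t)\to0$ as $t\to\infty$. See \cite{Vil}, and \cite{GPV,Mou} for the Maxwellian upper and lower bounds which justify the computation for our data.
\end{enumerate}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec:proof}

We admit the following two lemmas, which are proved in the next two sections.

\begin{lemma}\label{lem:kac}
Start the noisy dynamics from the initial law of Section \ref{sec:model}. It can be coupled with the Kac process so that, with probability at least $1-C/\Lambda$, the following holds up to kinetic time $2N^5$: the energies agree at the end of each block, and each process has at most one collision per block. Moreover, if $t\in(0,2N^5]$ is the end of a block, the law of the noisy state at time $t$ is within $C/\Lambda$ of $F_t\G$ in total variation.
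\end{lemma}

\begin{lemma}\label{lem:noise}
Let $1\le n\le N$, and let $F$ be a probability density on the phase space of $n$ disks, supported in $\{|\bv|\le2\Lambda\}$. Assume that $F$ and its Lipschitz constant in $\bv$ are at most $e^{\Lambda^{3/2}}$. The deterministic and the noisy dynamics started from $F$ can be coupled so that, with probability at least $1-e^{-\Lambda}$, at all microscopic times $s\le e^{\Lambda^2}/2$,
\[
|\bq-\tilde\bq|\le\epsilon/2\qquad\text{and}\qquad d(\pi,\tilde\pi)\le C/n .
\]
\end{lemma}

Our initial density and its Lipschitz constant are at most $C^N$, so Lemma \ref{lem:noise} applies to it. For any fixed $C$, the kinetic time $e^{CN}$ corresponds to $s\le e^{\Lambda^2}/2$. It is thus enough to prove both theorems for the noisy dynamics.

\subsection{Bounded times}

For a radial function $\varphi\in C^2_b$, let
\[
\mathcal Q_\varphi(\pi)=\frac12\int B\,(\varphi'+\varphi_*'-\varphi-\varphi_*)\,d\omega\,\pi(dv)\,\pi(dv_*).
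\]
Up to an error $O(t/N)$, the process $\hat\pi_t(\varphi)-\int_0^t\mathcal Q_\varphi(\hat\pi_u)\,du$ is a martingale. The energy per disk being bounded, the drift is bounded and the martingale has increments of variance $O(t/N)$. Hence $\hat\pi$ is tight, with continuous limit points.

Since $B$ grows linearly, $\mathcal Q_\varphi$ is continuous on sets of bounded energy. Every limit point is therefore a radial weak solution of \eqref{boltz} with energy at most $1$. By (B1) and Lemma \ref{lem:kac}, for every fixed $T$,
\begin{equation}\label{lln}
\sup_{t\le T}\big(d(\hat\pi_t,f_t)+d(\tilde\pi_t,f_t)\big)\to0\quad\text{in probability.}
\end{equation}

\subsection{Entropy}

Let $H_N(t)=\int F_t\log F_t\,d\G$, which is nonincreasing. We show that
\begin{equation}\label{entropy}
\limsup N^{-1}H_N(T)\le H(f_T).
\end{equation}
As in \cite{MM}, this follows from the lower semicontinuity of the entropy production. For a bounded continuous function $\psi(t,e,e_*,e',e_*')$, set
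\[
J_\psi(t,\pi)=\frac12\int B\,\Big(\psi(t,e,e_*,e',e'_*)+1-e^{\psi(t,e',e'_*,e,e_*)}\Big)\,d\omega\,\pi(dv)\,\pi(dv_*).
\]
Recall that $x\log(x/y)-x+y\ge x\psi-y(e^\psi-1)$, with equality for $\psi=\log(x/y)$. Apply this with $x=F_t(\be)$ and $y=F_t(\be')$, and use reversibility. One gets
\[
-H_N'(t)\ge N\,\E J_\psi(t,\hat\pi_t)-C_\psi ,
\]
where the constant accounts for the terms $i=j$. Since $H_N(0)=NH(f_0)$, \eqref{lln} yields
\[
\limsup N^{-1}H_N(T)\le H(f_0)-\int_0^TJ_\psi(t,f_t)\,dt .
\]
Let $\psi$ approximate truncations of $\log(ff_*/f'f_*')$, which depends only on time and on the energies. The last integral then tends to $\int_0^TD(f_t)\,dt$, and (B2) gives \eqref{entropy}.

\subsection{Exponential times}

Let $\mathcal F$ be a closed set of radial probability measures, and let $0<c<c'<\inf_{\mathcal F}H$. We claim that
\begin{equation}\label{escape}
\lim_{T\to\infty}\limsup\ \Prob\big(\tilde\pi_t\in\mathcal F\text{ for some }t\in[T+1,e^{cN}]\big)=0 .
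\end{equation}

Suppose first that the noisy dynamics starts from $\G$. The empirical measure changes only at collisions. By stationarity and the flux formula, the mean number of collisions per unit of kinetic time that end in $\mathcal F$ is at most $CN\,\G(|v_1|\mathbf 1_{\pi\in\mathcal F})$. By H\"older's inequality and Sanov's theorem, this quantity and $\G(\pi\in\mathcal F)$ are at most $e^{-c'N}$ for large $N$. So $\mathcal F$ is visited within time $e^{cN}$ with probability at most $2e^{-(c'-c)N}$.

Now let $T'\in[T,T+1]$ be the end of a block. By Lemma \ref{lem:kac}, we may restart the noisy dynamics at time $T'$ from $F_{T'}\G$. The resulting path law has relative entropy $H_N(T')\le H_N(T)$ with respect to the stationary one. By the entropy inequality, the probability in \eqref{escape} is at most
\[
\frac{H_N(T)+\log2}{(c'-c)N-\log 2}+\frac C\Lambda .
\]
By \eqref{entropy}, its upper limit is at most $H(f_T)/(c'-c)$. This tends to $0$ as $T\to\infty$, which proves \eqref{escape}.

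Take $\mathcal F=\{g:d(g,M)\ge\alpha/2\}$. By Pinsker's inequality, $\inf_{\mathcal F}H>0$ and $d(f_t,M)\to0$. Theorem \ref{thm1} thus follows from \eqref{lln} and \eqref{escape}. \hfill$\square$

\subsection{Recurrence}

\paragraph{1. Lower bound.}
We may assume $\kappa<\Delta S$. Since $f_0$ is not a Maxwellian, $H(f_1)<H(f_0)$. Let $\mathcal F=\{g:d(g,f_0)\le2\alpha\}$. By lower semicontinuity, for small $\alpha$,
\[
\inf_{\mathcal F}H>\max\big(H(f_1),\,\Delta S-\kappa\big).
\]
In particular $f_t\notin\mathcal F$ for $t\ge1$. By \eqref{lln} and \eqref{escape}, with probability tending to $1$, the measure $\tilde\pi_t$ avoids $\mathcal F$ on $[1,e^{N(\Delta S-\kappa)}]$.

\paragraph{2. Relaxation in total variation.}
Let $t_1\in[N^5,N^5+1]$ be the end of a block, and let $\mathcal T$ be the noisy transition operator over this time. Recall that $F_0=\prod_i(f_0/M)(v_i)$. Let $\bar F$ be its conditional expectation under $\G$ given the total energy. The measure $\nu=\bar F\G$ is invariant under $\mathcal T$ and under $\iota$.

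We have $F_0\le C^N$, and the energy per disk exceeds $1/2$ with probability tending to $1$. By \eqref{gap}, $F_{t_1}-\bar F\to0$ in $L^1(\G)$. By Lemma \ref{lem:kac}, the law of the noisy state at time $t_1$ is therefore within $o(1)$ of $\nu$. The same argument, applied to $f_0(v)/|Q|$ in place of $w$, gives
\begin{equation}\label{relax}
\mathcal T^*F_0-\bar F\to0\quad\text{in }L^1(\G).
\end{equation}

\paragraph{3. Upper bound.}
We reverse time in \eqref{relax}. Let
\[
A=\big\{z:\ d(\pi,f_0)\le\alpha/2,\ \ F_0\le e^{N(\Delta S+\kappa)}\big\}.
\]
By the law of large numbers, $A$ has probability $1-o(1)$ under $F_0\G$. So \eqref{relax} also holds with $F_0\mathbf 1_A$ in place of $F_0$. Moreover $\nu(\bar F\le e^{-\kappa N})\le e^{-\kappa N}$. Hence, on a set of $\nu$-measure $1-o(1)$,
\[
e^{N(\Delta S+\kappa)}\,\mathcal T^*\mathbf 1_A\ \ge\ \mathcal T^*(F_0\mathbf 1_A)\ \ge\ \bar F/2\ \ge\ e^{-\kappa N}/2 .
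\]
Since $\iota A=A$, we conclude from \eqref{rev} that
\[
\nu(\mathcal G)\to1,\qquad\text{where }\mathcal G=\{\mathcal T\mathbf 1_A\ge\varrho\},\quad\varrho=\tfrac12e^{-N(\Delta S+2\kappa)} .
\]

Run the chain $\mathcal T$ from $\nu$ during $J=\lceil e^{N(\Delta S+3\kappa)}\rceil$ transitions. By stationarity and Markov's inequality, with probability $1-o(1)$ at least half of them start in $\mathcal G$. By the Markov property, the probability that this happens and that $A$ is never reached is at most $(1-\varrho)^{J/2}\to0$.

The noisy gas thus visits $A$ between the times $t_1$ and $(J+1)t_1\le e^{N(\Delta S+4\kappa)}$, with probability tending to $1$. As $\kappa$ is arbitrary, Theorem \ref{thm2} is proved. \hfill$\square$

\section{Proof of Lemma \ref{lem:kac}}\label{sec:kac}

\subsection{Method}

We follow the scheme of \cite{Huv}. Starting from $\Pi_\be$, we compare the noisy and the uncoupled dynamics over one block, to first order in
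\[
p=N^2\epsilon\Theta\le2\epsilon\Lambda^{21}.
\]
By \eqref{flux}, the mean number of encounters in a block is at most $Cp\Lambda$. An encounter can be continued in two ways. In the \emph{virtual} continuation, the two disks pass through each other. In the \emph{real} one, they collide. In both cases the dynamics is uncoupled afterwards, with the same kicks.

Duhamel's formula expresses the first-order term as the difference of these two continuations. The remainder is controlled by the encounters that are followed by another one. There are at most $CN^6/p$ blocks before time $2N^5$, so we need an error $O(p\Lambda^{-7})$ per block.

\subsection{Elementary estimates}

Run two uncoupled disks from $\Pi_{(e_1,e_2)}$ during a block. Let $r(e_1,e_2)$ be the mean number of encounters for which one of the two continuations has a later encounter in the block. By Lemma \ref{lem:recoll} below, the symmetric set
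\[
\mathcal B=\{(e_1,e_2):\ e_1+e_2\le\Lambda^2/2,\ \ r(e_1,e_2)>\epsilon\}
\]
has area at most $\Lambda^{-32}$. Consequently the sets
\[
\mathcal B_1=\big\{x:|\{y:(x,y)\in\mathcal B\}|>\Lambda^{-16}\big\},\quad
\mathcal B_2=\big\{x:|\{y:(y,x-y)\in\mathcal B\}|>\Lambda^{-16}\big\}
\]
have length at most $\Lambda^{-16}$. Call $\be$ \emph{good} if, for all $i\ne j$,
\[
e_i\ge\Lambda^{-14},\qquad e_i\notin\mathcal B_1,\qquad e_i+e_j\notin\mathcal B_2,\qquad(e_i,e_j)\notin\mathcal B .
\]

The initial energies are independent with bounded densities, so they are good with probability $1-O(1/\Lambda)$. If $\be$ is good, a jump of the pair $(i,j)$ preserves $e_i+e_j$. It keeps $\be$ good unless $e_i'$ falls in a set of length at most $C\Lambda^{-14}+CN\Lambda^{-16}\le C\Lambda^{-14}$. By \eqref{kernel},
\begin{equation}\label{badrate}
\text{the Kac process leaves the good set at rate at most }CN\Lambda^{-7}.
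\end{equation}
It therefore stays good up to time $2N^5$ with probability $1-O(1/\Lambda)$.

\subsection{Proof of the lemma}

\paragraph{1. Duhamel's formula.}
Let $\be$ be good, and run the noisy and the uncoupled dynamics during one block, from the same point of law $\Pi_\be$ and with the same kicks. Let $X$ and $X^0$ be their final states. Let $\mathsf n$ be the number of encounters of the uncoupled path, and $X^k$ the final state of the real continuation of the $k$-th one. Let $\mathsf n'$ be the number of encounters for which one of the two continuations has a later encounter, of any pair. Note that $\mathsf n'\ge\mathsf n-1$.

Let $\mathcal E_0$ be the event that the initial point is not admissible, or that the noisy path has a rejected kick. For $|\varphi|\le1$,
\begin{equation}\label{duhamel}
\Big|\varphi(X)-\varphi(X^0)-\sum_{k=1}^{\mathsf n}\big(\varphi(X^k)-\varphi(X^0)\big)\Big|\le6\,\mathsf n'+4\cdot\mathbf 1_{\mathcal E_0}.
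\end{equation}
Indeed, the left side is always at most $2+2\mathsf n\le4+2\mathsf n'$. If $\mathsf n'=0$ and $\mathcal E_0$ does not occur, then either $\mathsf n=0$ and $X=X^0$, or $\mathsf n=1$ and $X=X^1$. In both cases the left side vanishes, and the noisy path has at most one collision.

We have $\Prob(\mathcal E_0)\le CN^2\epsilon^2+\beta(\be)$, where $\beta(\be)$ is the probability of an admissible start followed by a rejection.

\paragraph{2. Recollisions.}
Consider an encounter of the pair $(i,j)$. Later encounters of the same pair contribute $r(e_i,e_j)\le\epsilon$ to $\E\mathsf n'$.

Any other pair contains a disk $l\notin\{i,j\}$. Under \eqref{flux}, this disk is stationary and independent of the path of its partner. An encounter brings them within $4\epsilon$ of each other at some multiple of $\epsilon/\Lambda$, which has probability at most $C\epsilon\Lambda\Theta$. Summing over pairs,
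\[
\E\mathsf n'\le N^2\epsilon+C(p\Lambda)^2\le Cp\Lambda^{-7}.
\]

\paragraph{3. The first-order term.}
By invariance, $\E\varphi(X^0)=\Pi_\be\varphi$. The mean of the sum in \eqref{duhamel} is an integral against \eqref{flux}. The encounters in the last step contribute at most $Cp\Lambda/m\le Cp\Lambda^{-7}$. By \eqref{badrate}, so do those for which $\be'$ is not good.

The remaining encounters are followed by a complete step, to which we apply Lemma \ref{lem:mixing}. Without its indicator function, \eqref{flux} is invariant under a joint rotation of $\omega,\phi_i,\phi_j$. In both continuations, the position and direction of each disk thus have a law dominated by the uniform one, given the energies. The uncoupled dynamics preserves this property. Up to a relative error $CN\delta$, no disk starts the last step within distance $\delta$ of $\partial Q$.

Lemma \ref{lem:mixing} then allows us to replace $\varphi(X^k)-\varphi(X^0)$ by $\Pi_{\be'}\varphi-\Pi_\be\varphi$, with an error $CN\delta$. Removing the indicator function from \eqref{flux} costs $Cp\Lambda\epsilon$. What remains is exactly $h\,\mathcal L(\Pi_\cdot\varphi)(\be)$.

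Finally, the Kac process jumps twice in a block with probability at most $C(p\Lambda)^2$. In particular $e^{h\mathcal L}=1+h\mathcal L+O((p\Lambda)^2)$. We obtain
\begin{equation}\label{block}
\Big\|\,\Pi_\be\mathcal P^m-\int e^{h\mathcal L}(\be,d\be')\,\Pi_{\be'}\Big\|\le Cp\Lambda^{-7}+C\beta(\be).
\end{equation}
The same quantity bounds the probability of two collisions in the block.

\paragraph{4. Iteration.}
The first block has to be treated separately. The initial law is within $CN^2\epsilon^2$ of $w^{\otimes N}$. Under the latter, the law of any two disks is at most a constant times a stationary uncoupled law with bounded speeds. An encounter in the first block thus has probability $O(p)$, as has a jump of the Kac process. By Lemma \ref{lem:mixing}, the law at the end of this block is within $C/\Lambda$ of the mixture of the $\Pi_\be$ over the initial energies, up to the probability of a rejection.

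Now replace the following blocks, one after the other, by the ideal transition that appears in \eqref{block}. Markov kernels contract total variation, so the errors add up. The joint law of the energies at the ends of blocks and of the final state changes by at most the sum of two terms. The first is the probability that the Kac process leaves the good set. The second is the sum over blocks of the right side of \eqref{block}, averaged over the Kac law. The terms $p\Lambda^{-7}$ sum to $CN^6\Lambda^{-7}\le C/\Lambda$.

It remains to bound the rejections. On admissible configurations, the initial law and the mixtures of the $\Pi_\be$ over the Kac law are at most $C^N\G$. Under $\G$, a kick is rejected with probability at most $CN^2\delta$. The total contribution is at most $C^N\epsilon^{-C}\delta\le1/\Lambda$.

The mixture at time $t$ is within $CN^2\epsilon^2$ of $F_t\G$, and the lemma follows. \hfill$\square$

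\section{Proof of Lemma \ref{lem:noise}}\label{sec:noise}

\subsection{Method}

Two orbits with the same initial state separate exponentially fast once one of them is kicked. We shall instead compare two orbits with the same initial and final \emph{positions}. This boundary value problem is only polynomially ill-conditioned, because of the monotone quadratic form of semi-dispersing billiards \cite{SC,LW}.

Deducing shadowing from a bound on the inverse of the linearized problem is classical \cite{CP}, and statistical forms of shadowing are discussed in \cite{OW,Tup}. What we need in addition is that the map between the two initial states is injective and almost preserves volume.

In this section $R$ is a large parameter, and the exponents in $R^C$ and $R^{-C}$ are absolute constants. We consider $n\le R$ disks. If $n\ge2$, we assume that $\epsilon\ge1/R$ and that $n\epsilon$ is small. We fix
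\[
1\le V\le R/2,\qquad \eta\in[R^{-10}/2,R^{-10}],\qquad\gamma=R^{-20},
\]
and call $\Omega_V$ the set of admissible states with $|\bv|\le V$.

\subsection{Elementary estimates}

The system is a billiard in dimension $2n$, with at most $R^2$ faces $\{\rho_\ell=0\}$. Here $\rho_\ell$ is either the signed distance from some $q_i$ to $\partial Q$, or $|q_i-q_j|-\epsilon$. Within distance $1/(2R)$ of its face, $\rho_\ell$ is convex and $C^3$. It satisfies there $1\le|\nabla\rho_\ell|\le\sqrt2$, and its second and third derivatives are $O(R)$ and $O(R^2)$. Rebounds and collisions are specular reflections on the faces.

A point of $\Omega_V$ is \emph{regular} if, at each multiple of $\eta$ in $[0,R+\eta]$, its orbit satisfies three conditions:
\begin{enumerate}
\item[(i)] at most one face has $\rho_\ell\le2R\eta$;
\item[(ii)] all faces have $\rho_\ell\ge\gamma$;
\item[(iii)] if there is a face as in (i), the function $\rho(s)=\rho_\ell(\bq+s\bv)$ never satisfies both $|\rho|\le\gamma$ and $|\dot\rho|\le\gamma^{1/2}$ on $[0,\eta]$.
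\end{enumerate}

\begin{lemma}\label{lem:regular}
The irregular points have probability at most $R^{-2}$ under the uniform law on $\Omega_V$.
\end{lemma}

\begin{proof}
This law is invariant, and at most twice the uniform law without exclusion. For a given time and given faces, (i) fails with probability at most $C(R\eta)^2$, and (ii) with probability at most $C\gamma$.

Since $|\dot\rho|\le R$ and $|\ddot\rho|\le CR^3$, a failure of (iii) implies that $|\rho|\le2\gamma$ and $|\dot\rho|\le2\gamma^{1/2}$ at some multiple of $\gamma/R$. Free transport of the disks involved preserves volume, and a component of $\bv$ has density at most $CR$. For a given multiple, this event thus has probability at most $CR\gamma^{3/2}$.

Summing over times and faces gives $C(R^7\eta+R^3\gamma/\eta+R^5\gamma^{1/2})\le R^{-2}$.
\end{proof}

For $S\in[\gamma,R]$, let $\Omega^S$ be the set of regular points whose orbit satisfies (ii) at time $S$ as well. Let $0=s_0<\dots<s_J=S$ consist of $S$ and of the smaller multiples of $\eta$. Let $\Phi_j$ be the flow from $s_j$ to $s_{j+1}$. Fix a point of $\Omega^S$, and let $\bar z_j$ be its orbit at time $s_j$.

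On $[s_j,s_{j+1}]$, this orbit can approach only one face, by (i). By convexity, it meets that face at most once. If it does, then $|\dot\rho|\ge\gamma^{1/2}$ at that moment, by (iii), and the moment is at least $\gamma/R$ away from $s_j$ and $s_{j+1}$. If it does not, then $\rho\ge\gamma$ throughout, by (ii) and (iii). Applying the implicit function theorem to the time of reflection, we find that
\begin{equation}\label{smooth}
\Phi_j\text{ is }C^2\text{ on the ball of radius }R^{-C}\text{ about }\bar z_j,\text{ with derivatives bounded by }R^C .
\end{equation}
The orbits starting in this ball have the same reflection, if any, as that of $\bar z_j$. In local coordinates around $\bar\bz=(\bar z_0,\dots,\bar z_J)$, define a map between spaces of equal dimension by
\[
\Psi(z_0,\dots,z_J)=\Big(\bq_0,\ \bq_J,\ \big(z_{j+1}-\Phi_jz_j\big)_{0\le j<J}\Big).
\]

\begin{lemma}\label{lem:linear}
One has $\|D\Psi(\bar\bz)^{-1}\|\le R^C$.
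\end{lemma}

\begin{proof}
Let $(x,u)$ be a variation of $(\bq,\bv)$. In free flight, $\dot x=u$ and $\dot u=0$, so that $x\cdot u$ increases at rate $|u|^2$.

Consider a reflection with inward unit normal $\mathsf m$ and incoming velocity $\bv$, and let $U=1-2\mathsf m\otimes\mathsf m$. The point of impact varies by $y=x-(x\cdot\mathsf m)\bv/(\bv\cdot\mathsf m)$. The normal varies by $\mathcal Sy$, where the shape operator $\mathcal S$ is nonnegative by convexity. Differentiating the reflection law gives
\[
x^+=Ux,\qquad u^+=Uu-2(\bv\cdot\mathcal Sy)\mathsf m-2(\bv\cdot\mathsf m)\mathcal Sy .
\]
Hence $|x^+|=|x|$, and $x^+\cdot u^+-x\cdot u=2|\bv\cdot\mathsf m|\,y\cdot\mathcal Sy\ge0$.

Now let $\xi_j=(x_j,u_j)$ satisfy $\xi_{j+1}=D\Phi_j\xi_j+g_j$, with $|x_0|+|x_J|+\sum|g_j|\le1$. Interpolate between the times $s_j$ by the linearized flow. Put $\mu=\max|\xi_j|$ and $I=\int_0^S|u|^2ds$. The jumps $g_j$ change $x\cdot u$ by at most $2\mu+1$ in total, and the values of $x\cdot u$ at the two ends sum to at most $\mu$ in absolute value. Therefore
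\[
I\le3\mu+1 .
\]
On the other hand, $|x_j|\le1+\sqrt{RI}$. Each $s_j$ lies in a subinterval of $[0,S]$ of length $\gamma/R$ without reflection, so that $|u_j|\le1+\sqrt{RI/\gamma}$. Thus $\mu\le2+R^C\sqrt{3\mu+1}$, which forces $\mu\le R^{C'}$. Since the dimension is at most $R^C$, the lemma follows.
\end{proof}

\subsection{Proof of the lemma}

\begin{lemma}\label{lem:shadow}
There is an absolute constant $K\ge1$ with the following property, for large $R$. Fix $b\in\R^{2n}$ with $|b|\le R^{-K}$. Fix also a realization of kicks of size at most $R^{-K}$, possibly none, with at most one at each end of each interval $[s_j,s_{j+1}]$. Then there is an injective map $\Gamma$ on $\Omega^S$ such that:
\begin{enumerate}
\item $\Gamma$ coincides locally with $C^1$ diffeomorphisms whose Jacobians lie in $[1-1/R,1+1/R]$;
\item the kicked orbit of $\Gamma z$ has the same initial positions as the orbit of $z$, and the same final positions up to the translation $b$;
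\item the two orbits are within $R^{-30}$ of each other at the times $s_j$. The kicked one has no rejection, and at most one reflection in each interval.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\tilde\Psi$ like $\Psi$, with each $\Phi_j$ composed with the kicks at its ends. Kicks are affine maps close to the identity. By \eqref{smooth}, $\tilde\Psi-\Psi$ is $O(R^{C-K})$ in $C^1$ near $\bar\bz$.

By \eqref{smooth} and Lemma \ref{lem:linear}, we can choose first $C_1\ge30$, and then $K$, so that the following holds on the ball $\mathcal O$ of radius $R^{-C_1}$ about $\bar\bz$. Both $D\Psi(\bar\bz)^{-1}D\Psi$ and $D\Psi(\bar\bz)^{-1}D\tilde\Psi$ differ from the identity by at most $R^{-2}$ divided by the dimension. In particular, $\Psi$ and $\tilde\Psi$ are injective on $\mathcal O$. Their determinants there equal $\det D\Psi(\bar\bz)$ up to a factor $1+O(R^{-2})$.

By the contraction principle, the equation
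\[
\tilde\Psi(\bz)=(\bar\bq_0,\ \bar\bq_J+b,\ 0)
\]
has a solution with $|\bz-\bar\bz|\le R^{C-K}$. This is less than a quarter of the radius of $\mathcal O$ if $K$ is large. The solution is a kicked orbit, and we set $\Gamma\bar z_0=z_0$. Properties 2 and 3 hold by construction.

Let $\psi$ send an initial state to the initial and final positions of its orbit, and let $\tilde\psi$ do the same for the kicked orbit. The change of variables from $\bz$ to $(z_0,(z_{j+1}-\Phi_jz_j)_j)$ is triangular with determinant $1$. So $|\det D\psi(\bar z_0)|=|\det D\Psi(\bar\bz)|$, and likewise $|\det D\tilde\psi(z_0)|=|\det D\tilde\Psi(\bz)|$. Near $\bar z_0$ we have $\Gamma=\tilde\psi^{-1}\circ(\psi+(0,b))$, which gives property 1.

Finally, suppose that two points have the same image. Their orbits are close to the same kicked orbit, so the second one lies in the ball $\mathcal O$ of the first. The map $\Psi$ takes the same value on both, and therefore they coincide.
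\end{proof}

We now prove Lemma \ref{lem:noise}. Take $R=e^{\Lambda^2}$, $V=2\Lambda$ and $b=0$, so that $\delta\le R^{-K}$. Choose $\eta$ dividing $\theta$, and let $S\in[R/2,R]$ be a multiple of $\theta$. Condition on the kicks.

The product of $e^{\Lambda^{3/2}}$ with the volume of $\Omega_{V+1}$ is at most $R^{1/2}$. By Lemma \ref{lem:regular}, the irregular points have $F$-measure at most $R^{-3/2}$. For regular $z$, the image under $\Gamma$ of the density $F$ equals $F(z)(1+O(1/R))$ at $\Gamma z$. This differs from $F(\Gamma z)$ by at most $Ce^{\Lambda^{3/2}}/R$, because $\Gamma$ only moves the velocities. The image measure is thus within $CR^{-1/2}$ of $F$.

We can therefore couple two points $z,\tilde z$ of law $F$ so that $\tilde z=\Gamma z$ with probability $1-CR^{-1/2}\ge1-e^{-\Lambda}$. This is done for every realization of the kicks, so $\tilde z$ is independent of them. Its kicked orbit is then a realization of the noisy dynamics.

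On the event $\tilde z=\Gamma z$, the positions differ at all times by at most $R^{-30}+2R\eta\le\epsilon/2$. Each orbit has at most one collision per interval, and a collision moves the empirical measure by at most $C/n$. This gives the second bound. \hfill$\square$

\section{Uncoupled dynamics}\label{sec:unc}

\subsection{One disk}

Let $\Phi^\ell$ be the billiard flow at unit speed on $Q\times S^1$, and let $\lambda$ be the normalized volume. Baladi, Demers and Liverani \cite{BDL} proved that this flow mixes exponentially fast. In particular, for $C^2$ functions supported in the interior,
\begin{equation}\label{bdl}
\big|\lambda(\varphi\cdot\psi\circ\Phi^\ell)-\lambda(\varphi)\lambda(\psi)\big|\le Ce^{-c\ell}\|\varphi\|_{C^2}\|\psi\|_{C^2}.
\end{equation}

\begin{lemma}\label{lem:mixing}
Let an uncoupled disk with energy at least $\Lambda^{-14}$ start at distance more than $\delta$ from $\partial Q$. After one step, the law of its position and direction is within $C\delta$ of $\lambda$ in total variation.
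\end{lemma}

\begin{proof}
Let $k_x$ be the density, with respect to $\lambda$, of a kick from the point $x$. Let $x$ be the starting point, and let $y$ also be at distance more than $\delta$ from $\partial Q$. Since $k$ is even, the law after one step has a density at least $\lambda(k_x\cdot k_y\circ\Phi^\ell)$ at $y$. Here the distance traveled is $\ell\ge\Lambda^{-7}\theta=\Lambda^4$. By \eqref{bdl}, this density is at least $1-C\delta^{-10}e^{-c\Lambda^4}\ge1-\delta$. The remaining points $y$ have measure $O(\delta)$.
\end{proof}

\subsection{Two disks}

\begin{lemma}\label{lem:recoll}
One has $\displaystyle\int_{e_1+e_2\le\Lambda^2/2}r(e_1,e_2)\,de_1\,de_2\le\epsilon\Lambda^{-32}$.
\end{lemma}

\begin{proof}
\emph{1. Reduction to a stationary estimate.}
Integrating \eqref{flux} over the energies gives the flux of Lebesgue measure on the ball $|v_1|^2+|v_2|^2\le\Lambda^2$. The collision rule maps its incoming part onto its outgoing part. A real continuation is thus the uncoupled motion that follows an outgoing contact.

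Start two independent uncoupled disks with uniform positions, and with velocities of density proportional to $\min(1,(\Lambda+1-|v|)_+)$. This law is stationary. The integral in the lemma is at most $C\Lambda^4$ times the mean number of contacts that are followed by an encounter in the block.

There are at most $C\Lambda\Theta$ rebounds and kicks in a block. Between two of them the relative motion is a segment of bounded length, which contains a bounded number of contacts. Hence the integral is at most $C\Lambda^5\Theta\,\Prob(\mathcal A)$, where $\mathcal A$ is the event that some contact, at a time $s$, is followed by an encounter at a time $s'$.

\emph{2. Removing short returns and kicks.}
Set $R=\Lambda^{100}$, so that $R^{2K}\epsilon=1/R$ by the choice of $a$. By \eqref{flux}, outside an event of probability $C\epsilon\Lambda^2\Theta/R$, every contact occurs at distance at least $3\Lambda/R$ from $\partial Q$, and at least a time $1/R$ away from the kicks. In that case $s'-s\ge1/R$, because the two disks move freely for that long after the contact.

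Apply Lemma \ref{lem:noise} with $n=1$ to each disk. Outside a further event of probability $2e^{-\Lambda}$, two independent deterministic disks are within $2\epsilon$ of each other at times $s$ and $s'$. Round these times to multiples of $\epsilon/\Lambda$. The disks are then within $4\epsilon$ of each other and at distance at least $1/R$ from $\partial Q$, and $s'-s\ge1/(2R)$.

There are at most $C\Lambda\Theta/\epsilon$ choices of $s$, and by stationarity we may take $s=0$. The event $|q_1(0)-q_2(0)|\le4\epsilon$ has probability at most $C\epsilon^2$. Fix the values of $q_1(0)-q_2(0)$ and $v_1(0)$. The path of the first disk then becomes a function $y(q_2(0),\cdot)$ of the initial position of the second one. The state of the second disk has a density bounded by a constant times the uniform law on $\Omega_{2\Lambda}$.

\emph{3. Non-concentration.}
We use Section \ref{sec:noise} with $n=1$, $V=2\Lambda$ and the present value of $R$. By Lemma \ref{lem:regular}, the second disk is regular except with probability $CR^{-2}$. For a given $s'$, let
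\[
E=\big\{z\in\Omega^{s'}:\ |q(s')-y(q(0),s')|\le4\epsilon\big\}.
\]
Apply Lemma \ref{lem:shadow} without kicks, for each $b$ in a $9\epsilon$-separated subset of the disk of radius $R^{-K}$. There are at least $c(R^{-K}/\epsilon)^2$ such vectors. The map $\Gamma$ preserves $q(0)$ and translates $q(s')$ by $b$, so the corresponding images of $E$ are disjoint. They lie in $\Omega_{2\Lambda+1}$, and each has at least half the volume of $E$. Hence $E$ has probability at most $CR^{2K}\epsilon^2=C\epsilon/R$.

Summing over $s'$ and then over $s$, we obtain
\[
\Prob(\mathcal A)\le\frac{C\epsilon\Lambda^2\Theta}R+2e^{-\Lambda}+C\epsilon\Lambda\Theta\Big(\frac1{R^2}+\frac{\Lambda\Theta}R\Big)\le\frac{C\epsilon\Lambda^2\Theta^2}R .
\]
Since $\Theta\le2\Lambda^{19}$, the integral in the lemma is at most $C\epsilon\Lambda^{64}/R\le\epsilon\Lambda^{-32}$.
\end{proof}

\begin{thebibliography}{99}\small
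\bibitem{BDL} V. Baladi, M. Demers, C. Liverani, Exponential decay of correlations for finite horizon Sinai billiard flows, Invent. Math. 211 (2018).
\bibitem{BGN} P. B\'alint, T. Gilbert, P. N\'andori, D. Sz\'asz, I. P. T\'oth, On the limiting Markov process of energy exchanges in a rarely interacting ball-piston gas, J. Stat. Phys. 166 (2017).
\bibitem{BGST} P. B\'alint, T. Gilbert, D. Sz\'asz, I. P. T\'oth, What mathematical billiards teach us about statistical physics?, arXiv:2009.06284.
\bibitem{Bec} J. Beck, Deterministic approach to the kinetic theory of gases, J. Stat. Phys. 138 (2010).
\bibitem{BGS} T. Bodineau, I. Gallagher, L. Saint-Raymond, The Brownian motion as the limit of a deterministic system of hard-spheres, Invent. Math. 203 (2016).
\bibitem{Bou} T. Bodineau, I. Gallagher, L. Saint-Raymond, S. Simonella, Derivation of the Boltzmann equation from hard-sphere dynamics (after Y. Deng, Z. Hani, and X. Ma), S\'eminaire Bourbaki 1247, arXiv:2602.04407.
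\bibitem{Bol} L. Boltzmann, Entgegnung auf die w\"armetheoretischen Betrachtungen des Hrn. E. Zermelo, Ann. Phys. 57 (1896).
\bibitem{CP} S.-N. Chow, K. Palmer, On the numerical computation of orbits of dynamical systems: the higher dimensional case, J. Complexity 8 (1992).
\bibitem{DP} S. De Bi\`evre, P. Parris, A rigorous demonstration of the validity of Boltzmann's scenario for the spatial homogenization of a freely expanding gas and the equilibration of the Kac ring, J. Stat. Phys. 168 (2017).
\bibitem{DHM1} Y. Deng, Z. Hani, X. Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818.
\bibitem{DHM2} Y. Deng, Z. Hani, X. Ma, Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory, arXiv:2503.01800.
\bibitem{DN} D. Dolgopyat, P. N\'andori, The first encounter of two billiard particles of small radius, preprint (2016).
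\bibitem{Fou} F. Foug\`eres, On the derivation of the linear Boltzmann equation from the nonideal Rayleigh gas, arXiv:2404.03266.
\bibitem{GPV} I. Gamba, V. Panferov, C. Villani, Upper Maxwellian bounds for the spatially homogeneous Boltzmann equation, Arch. Ration. Mech. Anal. 194 (2009).
\bibitem{GG} P. Gaspard, T. Gilbert, Heat conduction and Fourier's law by consecutive local mixing and thermalization, Phys. Rev. Lett. 101 (2008).
\bibitem{Huv} F. Huveneers, Energy transport through rare collisions, arXiv:1106.5991.
\bibitem{IP} R. Illner, M. Pulvirenti, Global validity of the Boltzmann equation for a two-dimensional rare gas in vacuum, Comm. Math. Phys. 105 (1986); erratum and improved result, 121 (1989).
\bibitem{Kac1} M. Kac, Random walk and the theory of Brownian motion, Amer. Math. Monthly 54 (1947).
\bibitem{Kac2} M. Kac, Foundations of kinetic theory, Proc. Third Berkeley Symposium, vol. III (1956).
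\bibitem{Lan} O. E. Lanford, Time evolution of large classical systems, Lecture Notes in Physics 38 (1975).
\bibitem{LW} C. Liverani, M. Wojtkowski, Ergodicity in Hamiltonian systems, Dynamics Reported 4 (1995).
\bibitem{LM} X. Lu, C. Mouhot, On measure solutions of the Boltzmann equation, part I: moment production and stability estimates, J. Differential Equations 252 (2012).
\bibitem{MM} S. Mischler, C. Mouhot, Kac's program in kinetic theory, Invent. Math. 193 (2013).
\bibitem{Mou} C. Mouhot, Quantitative lower bounds for the full Boltzmann equation, part I: periodic boundary conditions, Comm. Partial Differential Equations 30 (2005).
\bibitem{OW} D. Ornstein, B. Weiss, Statistical properties of chaotic systems, Bull. Amer. Math. Soc. 24 (1991).
\bibitem{Sas} M. Sasada, Spectral gap for stochastic energy exchange model with nonuniformly positive rate function, Ann. Probab. 43 (2015).
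\bibitem{SC} Ya. G. Sinai, N. I. Chernov, Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls, Russian Math. Surveys 42 (1987).
\bibitem{Tup} P. Tupper, The relation between approximation in distribution and shadowing in molecular dynamics, SIAM J. Appl. Dyn. Syst. 8 (2009).
\bibitem{Vil} C. Villani, A review of mathematical topics in collisional kinetic theory, Handbook of Mathematical Fluid Dynamics, vol. I (2002).
\bibitem{Zer} E. Zermelo, \"Uber einen Satz der Dynamik und die mechanische W\"armetheorie, Ann. Phys. 57 (1896).
\end{thebibliography}

\end{document}
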